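\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\FP}{\mathbb{F}_P}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pD}[1]{{}^{p}\!D^{\ge #1}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Res}{\operatorname{Res}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\title{On the Conrad--Conrad--Gross Conjecture for Prime Values of
Inseparable Polynomials over $\Fq[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F\in\Fq[t,Y]$ be irreducible. Suppose that $F$ is a polynomial in $Y^p$, where $p$ is the characteristic, or in $Y^4$ if $p=2$. Conrad, Conrad and Gross found that the Bateman--Horn formula for the number of irreducible values $F(t,g(t))$ can fail for such $F$, and they conjectured a corrected formula. We prove their conjecture, with a power saving, for every fixed $q$ larger than a bound depending only on $\deg_YF$. The main step is a vanishing theorem, in a linear range of degrees, for the cohomology of a wildly ramified cover of affine space.
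\end{abstract}

\section{Introduction}
Let $\Fq$ have characteristic $p$, and let $k$ be its algebraic closure. For $A\in\Fq[t]$ put $|A|=q^{\deg A}$. The letter $\pi$ denotes a monic irreducible polynomial, and $\mu$ is the M\"obius function of $\Fq[t]$. Fix an irreducible $F\in\Fq[t,Y]$ of degree $D\ge1$ in $Y$, and write $F(g)$ for $F(t,g(t))$. If $n=\deg g$ is large, then $N:=\deg F(g)$ depends only on $n$. Let $\omega(A)$ be the number of solutions of $F(g)\equiv0\bmod A$, and set
\[
\mathfrak S(F)=\prod_\pi\frac{1-\omega(\pi)/|\pi|}{1-1/|\pi|},
\]
with the factors ordered by degree.

The analogue of the Bateman--Horn conjecture \cite{BH} predicts that $F(g)$ is irreducible for a proportion $\mathfrak S(F)/N$ of the $g$ of degree $n$. This can be false when $F$ is inseparable in $Y$. For instance, Swan's work \cite{Swan} shows that $g^8+t^3$ is never irreducible over $\mathbb F_2$. The following theorem of B.~Conrad, K.~Conrad and R.~Gross explains the failure.

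\begin{thm}[{\cite[\S\S4--5]{CCG}}]\label{periodic}
Assume that
\begin{equation}\label{hyp}
F\in\Fq[t,Y^p]\ \text{ if $p$ is odd},\qquad F\in\Fq[t,Y^4]\ \text{ if $p=2$}.
\end{equation}
There is a nonzero $M\in\Fq[t]$ such that, for $\deg g$ large, $\mu(F(g))$ depends only on $g\bmod M$, on $\deg g\bmod 4$ and on the leading coefficient of $g$.
\end{thm}

We assume \eqref{hyp} throughout. Since $F$ is not a $p$-th power, $\partial_tF\ne0$, and the resultant of $F$ and $\partial_tF$ with respect to $Y$ is nonzero. We take $M$ to be divisible by this resultant. The derivative of $F(g)$ is $(\partial_tF)(g)$, so $F(g)$ is squarefree whenever it is coprime to $M$. Define
\[
\Lambda_F(n)=1-\frac{\sum\mu(F(g))}{\sum|\mu(F(g))|},
\]
where both sums run over the $g$ of degree $n$ with $F(g)$ coprime to $M$. For large $n$ this depends only on $n\bmod4$, and it does not change when $M$ is replaced by a multiple. The conjecture of \cite[\S6]{CCG} is that, in the absence of local obstructions, the Bateman--Horn prediction becomes correct once it is multiplied by $\Lambda_F(n)$.

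Earlier results on prime values concern separable polynomials. For fixed $n$ and $q\to\infty$, see Pollack \cite{Pollack}, Bary-Soroker \cite{BS} and Entin \cite{Entin}. For $n\to\infty$, with $q$ a fixed and sufficiently large power of an odd prime, Sawin and Shusterman settled twin primes \cite{SS1} and the quadratic case \cite{SS2}. We know of no published case of the Conrad--Conrad--Gross conjecture in which $\Lambda_F(n)\neq0$. Our main result proves it in every degree over all large fields.

\begin{mainthm}\label{main}
For every $D$ there are $q_0$ and $\delta>0$ with the following property. Let $q\ge q_0$, and let $F\in\Fq[t,Y]$ be irreducible of degree $D$ in $Y$ and satisfy \eqref{hyp}. Then, as $n\to\infty$,
\[
\#\{g\in\Fq[t]:\deg g=n,\ F(g)\text{ irreducible}\}
=\Lambda_F(n)\,\mathfrak S(F)\,\frac{(q-1)q^n}{N}+O_F\big(q^{(1-\delta)n}\big).
\]
\end{mainthm}

We take $q_0>D$, so there are no local obstructions. The bound $q_0$ does not depend on $\deg_tF$. As $p\le D$, the condition on $q$ says that $q$ is a high power of $p$. We do not prove the conjecture for the finitely many $q<q_0(D)$.

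We combine vanishing of cohomology in a linear range with an exponential bound for Betti numbers. This strategy is that of Ellenberg, Venkatesh and Westerland \cite{EVW}. Sawin \cite{Sawin} applied it to factorization functions, using vanishing cycles and exterior powers of the permutation representation, and we use the same two tools. In our situation the roots of $F(g)$ never collide. All the ramification lies at infinity, where it is wild.

\subsection{Structure of the paper}
From now on $n$ is large in terms of $F$. Fix $g_0\in\Fq[t]$ of degree $n$ with $F(g_0)$ coprime to $M$. Put $v=n-\deg M$, and consider the affine space
\[
V=\{g_0+Mg_1:\deg g_1<v\}.
\]
For every $g\in V(k)$, the polynomial $F(g)$ is squarefree of degree $N$. Let $F_1,\dots,F_r$ be the irreducible factors of $F$ over $k$; they are Galois conjugate. Let $X$ be the $k$-variety of points $g\in V$ together with an ordering of the roots of $F(g)$, in which the roots of $F_1(g)$ come first, then those of $F_2(g)$, and so on. It is an \'etale $(S_{N/r})^r$-torsor over $V_k$.

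Given $e$ and $j$ with $ej\le N/r$, divide the first $ej$ indices into $j$ blocks of size $e$. Let $\sigma_i$ be an $e$-cycle on the $i$-th block, and let $\Gamma=\langle\sigma_1,\dots,\sigma_j\rangle$. Fix a prime $\ell\ne p$ and a character $\chi$ of $\Gamma$ with $\chi(\sigma_i)\ne1$ for all $i$.

In \S\ref{stalks} we study $X$ locally at infinity. In \S\ref{global} we pass from this local information to the cohomology of $X$.

\begin{mainthm}\label{vanish}
There are an odd integer $e\ge7$ and a constant $0<c<1/(3De)$, depending only on $D$, with the following property. For $j=\lfloor cn\rfloor$ and $i<j/3$, the character $\chi$ does not occur in $H^i(X,\Ql)$.
\end{mainthm}

The cycles $\sigma_i$ are even, so Theorem \ref{vanish} does not exclude the sign character. That character is the source of the factor $\Lambda_F(n)$. In \S\ref{sums} we apply the theorem to the sums
\[
S(m)=\sum_{g\in V(\Fq)}\ \sum_{\substack{A\mid F(g)\text{ monic}\\ \deg A=m}}\mu(A).
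\]

\begin{mainthm}\label{middle}
There is a constant $C_0$, depending only on $D$, such that
\[
|S(m)|\le C_0^{\,n}\,q^{v-j/6}\qquad\text{for }Dej<m<N-Dej.
\]
\end{mainthm}

The remaining $S(m)$ can be evaluated directly. In \S\ref{final} we do this and obtain the following count, from which Theorem \ref{main} follows.

\begin{mainthm}\label{class}
Let $q\ge q_0$, and let $\mu_V$ be the common value of $\mu(F(g))$ on $V(\Fq)$. Then
\[
\#\{g\in V(\Fq):F(g)\text{ irreducible}\}=(1-\mu_V)\,\mathfrak S_M\,\frac{q^v}{N}+O_F\big(q^{(1-\delta)n}\big),
\]
where $\mathfrak S_M=\mathfrak S(F)\prod_{\pi\mid M}(1-\omega(\pi)/|\pi|)^{-1}$.
\end{mainthm}

For example, let $F=Y^p+t$ and $q\equiv1\bmod4$. Here $M=1$ and $\mathfrak S(F)=1$, and Pellet's formula gives $\mu(F(g))=(-1)^n$ for monic $g$. So for $q\ge q_0$ and $n$ odd, there are asymptotically $2q^n/(pn)$ monic $g$ of degree $n$ with $g^p+t$ irreducible.

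\section{Preliminaries}
\subsection{Perverse sheaves and nearby cycles}
All sheaves have coefficients in $\Ql$. On a smooth variety of pure dimension $v$, the constant sheaf lies in $\pD{v}$. For $\mathcal K\in\pD{a}(Y)$ we use the following facts from \cite[\S\S4.1--4.2]{BBD}.
\begin{itemize}
\item[(P1)] The restriction of $\mathcal K$ to a locally closed subscheme, locally defined by $s$ equations, lies in $\pD{a-s}$.
\item[(P2)] If the fibers of $f\colon Y\to Y'$ have dimension at most $s$, then $Rf_*\mathcal K$ and $Rf_!\mathcal K$ lie in $\pD{a-s}$. If $f$ is affine, then $Rf_!\mathcal K\in\pD{a}$.
\item[(P3)] If $Z\subseteq Y$ is closed, then $H^i_Z(Y,\mathcal K)=0$ for $i<a-\dim Z$.
\end{itemize}
Let $\mathcal L(x)$ be the Artin--Schreier sheaf attached to $w^p-w=x$ and a fixed nontrivial character of $\mathbb F_p$. We have $\mathcal L(x^p)\cong\mathcal L(x)$. We need two properties of nearby cycles over a strictly henselian trait.
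\begin{itemize}
\item[(N1)] Nearby cycles commute with smooth pullback. By a theorem of Gabber \cite[Thm.~4.7]{Illusie}, they also commute with exterior tensor products over the trait.
\item[(N2)] Let $\zeta$ be a uniformizer and $Q\ge1$. The nearby cycles of $\mathcal L(x/\zeta^Q)$ on the affine $x$-line vanish \cite[Thm.~2.4.4]{KL}.
\end{itemize}

\subsection{Sums of Betti numbers}
The next bound is obtained as in Katz \cite{Katz}.

\begin{lem}\label{betti}
Let $Y\subseteq\Aa^s_k$ be smooth, of pure dimension, and defined by $s'$ equations of degree at most $b$. The sum of its Betti numbers is at most
$2(s+1)2^{s'}\binom{s+s'}{s}(1+b)^s$.
\end{lem}
\begin{proof}
By Adolphson and Sperber \cite[Thm.~5.27]{AS}, the Euler characteristic of $Y$, and of each of its linear sections, is at most $B=2^{s'}\binom{s+s'}{s}(1+b)^s$ in absolute value. Let $Y'$ be a general hyperplane section. By the affine weak Lefschetz theorem (see \cite{Katz}), $H^i(Y)\to H^i(Y')$ is bijective for $i<\dim Y-1$ and injective for $i=\dim Y-1$. Also $H^i(Y)=0$ for $i>\dim Y$. So the sum for $Y$ exceeds the sum for $Y'$ by at most $2B$, and we conclude by induction.
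\end{proof}

\subsection{A Gauss sum identity}
Let $W$ be the ring scheme of Witt vectors of length $1$ if $p$ is odd, and of length $2$ if $p=2$. A tilde denotes the coefficientwise Teichm\"uller lift of a polynomial. Fix a faithful character $\psi$ of $W(\mathbb F_p)$, and extend it to $W(\mathbb F_{p^\nu})$ by the trace. Put $\gamma=-\sum_{x\in\mathbb F_p}\psi(\tilde x^2)$. This number is nonzero.

\begin{lem}\label{gauss}
Let $A\in\mathbb F_{p^\nu}[t]$ be monic and squarefree of degree $m$. Let $\tau_A(x)$ be the coefficient of $t^{m-1}$ in the remainder of $\tilde x^2\tilde A'$ modulo $\tilde A$. Then
\[
\sum_{\deg x<m}\psi(\tau_A(x))=\mu(A)\,\gamma^{\nu m},
\]
where $x$ and $\mu$ are taken over $\mathbb F_{p^\nu}$.
\end{lem}
\begin{proof}
By the residue formula, $\tau_A(x)$ is the trace of $\tilde x^2$ in the \'etale algebra $W(\mathbb F_{p^\nu})[t]/\tilde A$. This algebra is a product of rings $W(\mathbb F_{p^s})$, one for each prime factor of $A$. In each of them, the square of any lift of $x$ is the Teichm\"uller lift of $x^2$. So it suffices to show that
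\[
\sum_{x\in\mathbb F_{p^s}}\psi(\tilde x^2)=-\gamma^s .
\]
This is a Hasse--Davenport relation. Indeed, consider the $L$-function of these sums. Its coefficient of degree $i$ is the sum of $\psi(\sum\tilde\alpha^2)$ over the monic polynomials $\prod(t-\alpha)\in\mathbb F_p[t]$ of degree $i$. For $i\ge2$ the summand is a constant times a nontrivial additive character of the coefficient of $t^{i-2}$. Hence the $L$-function is $1-\gamma T$.
\end{proof}

\subsection{A compactification of $X$}\label{compact}
Write $F=\Phi(t,Y^P)$, where $P$ is a power of $p$ and $\Phi$ is separable of degree $d$ in its second variable. By \eqref{hyp}, $P\ge3$. Let $\phi(t)$ be the leading coefficient of $\Phi$, and let $y_1(t),\dots,y_d(t)$ be its roots, which we call the \emph{branches}. Since $\partial_t\Phi$ is coprime to $\Phi$, no derivative $y_i'$ is identically zero.

Put $u=t^P$. For a polynomial or a separable algebraic function $a(t)$, define $\hat a$ by $\hat a(t^P)=a(t)^P$. Consider the vector space
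\[
E=\{(H,z):\ H=z\hat g_0+\hat Mh,\ \ h\in k[u],\ \deg h<v,\ z\in k\}.
\]
We view $H$ as a section of $\OO(n)$ on the projective $u$-line. The map $g\mapsto(\hat g,1)$ is a universal homeomorphism from $V_k$ onto $\{z\ne0\}\subset\PP(E)$. It does not affect \'etale covers or cohomology, so we regard $X$ as a cover of this open set. For $(H,z)\neq0$,
\[
f_{H,z}=z^d\,\Phi\big(t,H(t^P)/z\big)
\]
is a nonzero section of $\OO(N)$ on the $t$-line. We have $f_{\hat g,1}=F(g)$ and $f_{H,0}=\phi(t)H(t^P)^d$.

Let $C$ be the smooth projective model of the curve $\Phi=0$ over $k$, and let $C_1$ be the component belonging to $F_1$. A root $a$ of $F(g)$ gives the smooth point $(a,g(a)^P)$ of this curve. Thus $X\subseteq\PP(E)\times C^N$. Let $\overline X$ be its closure. It is finite over $\PP(E)$, and $X$ is its open subset $z\ne0$. Let $\mathcal S$ be the derived direct image of $\Ql$ under $X\hookrightarrow\overline X$. By (P2), $\mathcal S\in\pD{v}$.

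Choose $\rho_i$ with $\rho_i^{P-1}=1/\hat y_i'$, and put $\Theta_i=\hat y_i\rho_i^P$. Then $\Theta_i'=\rho_i$. For each nonzero $\Theta\in\sum_i\FP\Theta_i$, write
\begin{equation}\label{level}
\Theta=\theta^{P/Q},
\end{equation}
where $\theta$ is separable over $k(u)$ and the divisor $Q$ of $P$ is as small as possible. We call $Q$ the \emph{level} of $\Theta$. If $Q>1$, then $\theta'\ne0$.

Fix a finite set $\Sigma$ in the projective $t$-line, with image $\hat\Sigma$ in the $u$-line, such that the following hold.
\begin{itemize}
\item $\Sigma$ contains $\infty$ and the zeros of $M\phi$.
\item Outside $\Sigma$, the branches take distinct values and have nonzero derivatives.
\item For every $\Theta$ in \eqref{level}, all determinations of $\theta'$ (if $Q>1$) or of $\theta$ (if $Q=1$) are nonzero outside $\hat\Sigma$.
\end{itemize}
The set $\Sigma$ does not depend on $n$.

\begin{defn}
A zero of $H$ is \emph{plain} if it is simple and lies outside $\hat\Sigma$.
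\end{defn}

By a theorem of Jordan \cite[\S3.3]{DM}, a primitive permutation group of large enough degree contains the alternating group as soon as it has a nontrivial element moving at most $P$ points. Fix an odd $e>\max(P,6)$ such that this holds in all degrees $\ge e$. Put
\[
j=\lfloor cn\rfloor,\qquad K=2(e+2)j,\qquad L=2DK,
\]
where $c>0$ is sufficiently small in terms of $D$.

\section{Calculation of the Stalks at Infinity}\label{stalks}
A block is \emph{collapsed} at a point of $\overline X$, or of $C_1^{ej}$, if its $e$ coordinates in $C_1$ coincide. A set $J$ of collapsed blocks is \emph{separated} if the resulting points of $C_1$ lie over distinct points $a_i\notin\Sigma$ of the $t$-line. The $\chi_J$-part of a complex is its isotypic summand for the restriction of $\chi$ to $\langle\sigma_i:i\in J\rangle$. This section proves the following statement.

\begin{prop}\label{stalk}
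There is a closed set $Z\subseteq\PP(E)$ with $\dim Z\le v-(e+1)j$ and the following property. If $\xi\in\overline X(k)$ does not lie over $Z$, and $J$ is a separated set of blocks collapsed at $\xi$, then the $\chi_J$-part of $\mathcal S_\xi$ has no cohomology in degrees less than $|J|$.
\end{prop}

A block can collapse only where $z=0$. By smooth base change we may work over $E\setminus\{0\}$ in place of $\PP(E)$. Fix a closed point $(H_0,0)\ne0$, and let $U$ be the strict henselization of $E$ there. Let $U_{\bar\eta}$ be the geometric generic fiber of $U$ over the strict henselization of the $z$-line at $0$.

Over $U$ the divisor of $f_{H,z}$ splits into disjoint \emph{clusters} $\Pi_a$, one for each zero $a$ of $f_{H_0,0}$. Suppose that $a\notin\Sigma$, and that $a^P$ is a zero of $H_0$ of multiplicity $\varepsilon$. Over $z\ne0$, the cluster $\Pi_a$ is then the disjoint union of $d$ \'etale covers of degree $P\varepsilon$,
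\[
\Omega_{a,i}=\{t\text{ near }a:\ H(t^P)=z\,y_i(t)\},\qquad 1\le i\le d .
\]

\subsection{The cluster at a plain zero}
Adjoin $\zeta$ with $\zeta^{P-1}=z$. A plain zero $a^P$ of $H_0$ extends to a zero $b\in\OO(U)$ of $H$. Choose $\lambda_b\in\OO(U)$ with $\lambda_b^{P-1}=H'(b)$. Under a variation $\dot H$ of $H$, the zero varies by $\dot b=-\dot H(b)/H'(b)$.

\begin{lem}\label{AS}
Over $U[\zeta^{\pm1}]$, the cover $\Omega_{a,i}$ is isomorphic to the $\FP$-torsor
\begin{equation}\label{torsor}
w^P-w=\Theta_i(b)\,(\lambda_b/\zeta)^P .
\end{equation}
If one branch is chosen at each plain zero, the fiber product of the corresponding torsors is connected.
\end{lem}
\begin{proof}
We begin with the second claim. A nontrivial character of the product of the groups $\FP$ gives the sheaf $\mathcal L(\varphi/\zeta^P)$, where $\varphi=\sum_bc_b\Theta_i(b)\lambda_b^P$ and the $c_b\in\FP$ are not all zero. Along $\zeta=0$,
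\[
d\varphi(\dot H)=-\sum_b c_b\,\rho_i(b)\,\lambda_b\,\dot H(b).
\]
There are fewer than $v$ plain zeros, so this linear form is nonzero. Hence $\varphi\bmod\zeta$ is not a $p$-th power, and $\varphi/\zeta^P$ is not of the form $w^p-w$. This proves connectedness.

For the first claim, put $y=y_i$ and $\kappa=\lambda_b\rho_i(b)$, so that $\kappa^{1-P}=\hat y'(b)/H'(b)$. Near $a^P$, the function $H$ is a unit times $u-b$. Therefore
\[
\hat y(u)=\hat y(b)+\kappa^{1-P}H(u)+\beta(u)H(u)^2
\]
with $\beta$ regular. On the strictly local scheme over $U[\zeta]$ defined near $a$ by $H(t^P)=zy(t)$, this reads
\[
y^P-\kappa^{1-P}zy=\hat y(b)+\beta z^2y^2 .
\]
So $w_0=\kappa y/\zeta$ satisfies
\[
w_0^P-w_0=\Theta_i(b)(\lambda_b/\zeta)^P+\zeta^{P-2}\kappa^P\beta y^2 .
\]
The last term is regular on a strictly local scheme, so it equals $w_1^P-w_1$ for some regular $w_1$. Then $w_0-w_1$ maps $\Omega_{a,i}$ to \eqref{torsor}. Both covers are \'etale of degree $P$ and the target is connected, so the map is an isomorphism.
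\end{proof}

The scheme of orderings of a torsor is a disjoint union of copies of that torsor. Consequently, the direct image of $\Ql$ from the scheme of orderings of all the clusters at plain zeros is a sum of sheaves
\begin{equation}\label{sheaves}
\mathcal L\Big(\sum_b\Theta_b(b)(\lambda_b/\zeta)^P\Big),\qquad \Theta_b\in\sum_i\FP\Theta_i .
\end{equation}
Suppose that some $\Theta_b$ is nonzero, and let $Q$ be the largest level that occurs. If $\Theta_b$ has level $Q$, define $\theta_b$ by \eqref{level}. Otherwise put $\theta_b=0$. After extracting $p$-th roots, \eqref{sheaves} becomes $\mathcal L(\varphi/\zeta^Q)$, where $\varphi$ is regular and
\[
\varphi\equiv\sum_b\theta_b(b)\lambda_b^Q \pmod\zeta .
\]
We call such a $\varphi$ a \emph{phase}. Note that $\theta_b(b)\lambda_b=\lambda_b^P\Res_b(\theta_b\,du/H)$, and that $p$-th powers have zero differential. So at the closed point, for variations fixing $\zeta$,
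\begin{equation}\label{dphi}
-d\varphi(\dot H)=
\begin{cases}
\displaystyle\sum_b\Res_b\frac{\lambda_b^Q\,\theta_b'\,\dot H\,du}{H_0} & \text{if }Q>1,\\[10pt]
\displaystyle\sum_b\Res_b\frac{\lambda_b^P\,\theta_b\,\dot H\,du}{H_0^2} & \text{if }Q=1.
\end{cases}
\end{equation}

\subsection{The cluster at a zero of high multiplicity}
\begin{lem}\label{monodromy}
Let $a\notin\Sigma$ and suppose that $P\varepsilon\ge e$. The monodromy group of $\Pi_a$ over $U_{\bar\eta}$ contains $\prod_i\Alt(\Omega_{a,i})$.
\end{lem}
\begin{proof}
Write $\Omega_i=\Omega_{a,i}$, and let $G$ be the monodromy group over $U[1/z]$. The group over $U_{\bar\eta}$ is normal in $G$. The quotient is solvable, being a quotient of an inertia group. As alternating groups of degree $\ge5$ are perfect, it suffices to prove the claim for $G$.

Denote divided differences by square brackets. Consider the strictly local scheme over $U$ defined near $t_1=t_2=a$ by
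\[
H(t_1^P)=zy_i(t_1),\qquad (t_1-t_2)^{P-1}H[t_1^P,t_2^P]=z\,y_i[t_1,t_2].
\]
The Jacobian of these equations with respect to $z$ and the constant term of $h$ is $\pm M(a)^Py_i'(a)\ne0$. So the scheme is regular, and hence irreducible. Over $z\ne0$ it parametrizes pairs of distinct points of $\Omega_i$. Thus $G$ is doubly transitive on $\Omega_i$.

For $i\ne i'$, the equations $H(t_1^P)=zy_i(t_1)$ and $H(t_2^P)=zy_{i'}(t_2)$ have Jacobian $\pm M(a)^P(y_i(a)-y_{i'}(a))\neq0$. In the same way, $G$ is transitive on $\Omega_i\times\Omega_{i'}$.

The covers $\Omega_i$ are defined over the part $z\neq0$ of a connected \'etale neighborhood of $(H_0,0)$, and we may assume that their monodromy group there is still $G$. At a general closed point of $z=0$ in this neighborhood, the zero $a^P$ splits into $\varepsilon$ plain zeros. Apply Lemma \ref{AS} at such a point. It gives an element of $G$ that moves exactly $P$ points of $\Omega_i$. By the choice of $e$, the image of $G$ in the symmetric group of $\Omega_i$ contains $\Alt(\Omega_i)$.

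The derived group $G'$ therefore lies in $\prod_i\Alt(\Omega_i)$ and maps onto each factor. Suppose that it does not map onto $\Alt(\Omega_i)\times\Alt(\Omega_{i'})$. By Goursat's lemma its image is the graph of an isomorphism. Since the degree is at least $7$, this isomorphism comes from a unique bijection $\Omega_i\to\Omega_{i'}$. The graph of that bijection is $G$-stable, contradicting transitivity. So $G'$ maps onto every pair of factors. The factors are perfect, so $G'$ is the whole product \cite[Lem.~5.2.2]{Ribet}.
\end{proof}

\subsection{Stationary phases}
\begin{defn}
Suppose that $H_0$ has at least $n-K$ plain zeros. We call $H_0$ \emph{stationary} if there are a phase $\varphi$ and an effective divisor $\Delta$ of degree at most $L$, supported on $\hat\Sigma$ and the non-plain zeros of $H_0$, such that \eqref{dphi} vanishes on all sections $\dot H$ of $\OO(n)(-\Delta)$.
\end{defn}

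\begin{lem}\label{stationary}
The stationary polynomials lie in a variety of dimension at most $5n/6+O(L)$, with an absolute implied constant.
\end{lem}
\begin{proof}
Write $H$ for $H_0$. At the cost of $K$ parameters and finitely many choices, we fix the non-plain zeros of $H$, the divisor $\Delta$ and the level $Q$. Let $\Delta_0$ be the monic polynomial defining the finite part of $\Delta$. Put $s=1$ and $\vartheta_b=\Delta_0\theta_b'$ if $Q>1$. Put $s=2$ and $\vartheta_b=\Delta_0\theta_b$ if $Q=1$.

By Serre duality, the principal parts in \eqref{dphi} belong to one rational section of $\Omega^1\otimes\OO(-n)(\Delta)$ that is regular away from the plain zeros. Multiply it by $\Delta_0H^s/du$. We obtain a polynomial $R$ of degree at most $(s-1)n+L$ such that, at every plain zero $b$,
\begin{equation}\label{contact}
R(b)=\lambda_b^Q\vartheta_b(b)\quad(Q>1),\qquad
R\equiv\lambda_b^P\vartheta_b \bmod (u-b)^2\quad(Q=1).
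\end{equation}
By the choice of $\Sigma$, we have $\vartheta_b(b)\ne0$ whenever $\theta_b\ne0$. In particular $R\ne0$. We make two observations.
\begin{itemize}
\item[(a)] Once $R$ is fixed, every point $(b,H'(b))$ lies on a fixed plane curve. Indeed, either $R(b)=0$, or \eqref{contact} leaves finitely many values of $H'(b)=\lambda_b^{P-1}$ for a given $b$.
\item[(b)] By Hermite interpolation, $H$ is determined by $\lceil(n+1)/2\rceil$ of the points $(b,H'(b))$.
\end{itemize}
If $Q>1$, then $R$ has at most $L+1$ coefficients, and (a) and (b) give the bound $n/2+O(L)$.

Now let $Q=1$. Put $G_b=R-\lambda_b^P\vartheta_b$, and call $b$ \emph{triple} if $G_b$ vanishes to order at least $3$ at $b$. Let $n_1=\lceil(n+L+1)/3\rceil$.

Suppose first that there are at least $n_1$ triple zeros. The points $(b,H'(b))$ for $n_1$ of them depend on $2n_1$ parameters, and they determine $R$ up to finitely many choices. By (a) and (b), a further $\lceil(n+1)/2\rceil-n_1$ parameters determine $H$. The total is $5n/6+O(L)$.

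It remains to treat an irreducible family whose generic member has fewer than $n_1$ triple zeros. We work in the field generated over $k$ by the coefficients of $R$, the plain zeros and the leading coefficient of $H$, together with the $\lambda_b$ and the choices of the functions $\vartheta_b$. The last two give a finite separable extension. We bound the dimension of the space of $k$-derivations of this field, or of a finite extension of it. A derivation is denoted by a dot, and acts on polynomials through their coefficients.
\begin{itemize}
\item Let $p$ be odd. Differentiating $G_b(b)=G_b'(b)=0$ gives
\[
\dot R(b)=0,\qquad \dot R'(b)+G_b''(b)\,\dot b=0 .
\]
The first equations confine $\dot R$ to a space of dimension $O(L)$. The second determine $\dot b$ from $\dot R$ unless $b$ is triple. So the dimension is at most $n_1+O(L)$.

\item Let $p=2$. Adjoin the square roots of the coefficients of $R$. Write $R=R_0^2+uR_1^2$ and $\vartheta_b=\vartheta_{b,0}^2+u\vartheta_{b,1}^2$. Then
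\[
G_b=G_{b,0}^2+uG_{b,1}^2,\qquad G_{b,i}=R_i+\lambda_b^{P/2}\vartheta_{b,i},
\]
and \eqref{contact} says that $G_{b,0}(b)=G_{b,1}(b)=0$. Since $4\mid P$, the element $\lambda_b^{P/2}$ is a square. Hence
\[
\dot R_i(b)+G_{b,i}'(b)\,\dot b=0\qquad(i=0,1).
\]
If $b$ is not triple, one of the $G_{b,i}'(b)$ is nonzero. Then $\dot b$ is determined by $(\dot R_0,\dot R_1)$, and there is a nontrivial linear relation between $\dot R_0(b)$ and $\dot R_1(b)$. There are at least $n/2$ such $b$. Any $\lfloor n/2\rfloor$ of these relations are independent on pairs of polynomials of degree at most $(n+L)/2$. So the dimension is at most $n/2+n_1+O(L)$.
\end{itemize}
In both cases the bound is at most $5n/6+O(L)$.
\end{proof}

\subsection{Proof of Proposition \ref{stalk}}
Let $Z$ be the closure in $\PP(E)$ of the points $(H_0,0)$ for which $H_0$ is stationary or has fewer than $n-K$ plain zeros. In the second case $H_0$ has at most $n-K/2$ distinct zeros outside $\hat\Sigma$, so these points form a set of dimension at most $n-(e+2)j$. Together with Lemma \ref{stationary}, this gives $\dim Z\le v-(e+1)j$ for small $c$ and large $n$.

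Let $\xi$ lie over $(H_0,0)\notin Z$. Let $\mathcal A$ be the set of zeros $a$ of $f_{H_0,0}$ for which $a^P$ is not a plain zero of $H_0$. Then
\begin{equation}\label{small}
\sum_{a\in\mathcal A}\deg\Pi_a\le DK+\deg\phi\le L-\deg M-1 .
\end{equation}
For $i\in J$, the cluster at $a_i$ has at least $e$ points on one branch. So $a_i\in\mathcal A$, and Lemma \ref{monodromy} applies to it.

We first show that the clusters in $\mathcal A$ vary independently over the $z$-line. For an effective divisor $\Pi$ on the $t$-line, let $\hat\Pi$ be its direct image on the $u$-line. The pullback of $\hat\Pi$ contains $\Pi$. Hence $z$ and the restriction of $h\in H^0(\OO(v-1))$ to $\hat\Pi$ determine the restriction of $f_{H,z}$ to $\Pi$.

For $a\in\mathcal A$, let $W_a$ be the scheme of triples $(z,\Pi,\bar h)$, where $\deg\Pi=\deg\Pi_a$, where $\bar h$ is a section of $\OO(v-1)$ on $\hat\Pi$, and where the resulting section of $\OO(N)$ on $\Pi$ is zero. Let $\mathcal W$ be the fiber product of the $W_a$ over the $z$-line. Let $E'$ be the scheme of points $(H,z)$ together with disjoint divisors of these degrees on which $f_{H,z}$ vanishes. By Hensel's lemma, $E'\to E$ is \'etale at the point given by our clusters. By \eqref{small} and the Chinese remainder theorem, $E'$ is an affine bundle over an open subset of $\mathcal W$. Thus $U\to\mathcal W$ is essentially smooth. The tangent space of its fiber at the closed point is $H^0(\OO(n)(-\Delta))$, where
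\[
\Delta=\sum_{a\in\mathcal A}\hat\Pi_a+(\text{zeros of }\hat M)+\infty,\qquad \deg\Delta\le L .
\]

Let $X_\xi$ be the part $z\ne0$ of the component of $\overline X\times_{\PP(E)}U$ through $\xi$. Its cohomology is $\mathcal S_\xi$. By the Hochschild--Serre spectral sequence, it suffices to prove the vanishing for $X_{\xi,\bar\eta}$.

The point $\xi$ assigns a cluster to each index. It also assigns a branch when the cluster lies outside $\Sigma$. For $a\in\mathcal A$, consider the finite scheme of orderings of $\Pi_a$ by the indices assigned to it. If $a=a_i$ with $i\in J$, we also require each root to lie on its assigned branch. Over $z\neq 0$ this scheme is pulled back from an \'etale neighborhood in $W_a$. Let $\mathcal G_a$ be the direct image of its constant sheaf on that neighborhood.

Now $X_{\xi,\bar\eta}$ is open and closed in the product of these schemes with the scheme of orderings of the remaining clusters. So its cohomology is a direct summand of a sum of complexes
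\begin{equation}\label{product}
R\Gamma\Big(U_{\bar\eta},\ \mathcal L'\otimes\bigotimes_{a\in\mathcal A}\mathcal G_a\Big),
\end{equation}
with $\mathcal L'$ as in \eqref{sheaves}. This is equivariant for the $\sigma_i$ with $i\in J$, and $\sigma_i$ acts only on the factor $\mathcal G_{a_i}$. There are two cases.
\begin{itemize}
\item Suppose that $\mathcal L'=\mathcal L(\varphi/\zeta^Q)$ for a phase $\varphi$. Since $H_0$ is not stationary, $d\varphi$ is nonzero on the fiber of $U\to\mathcal W$. So, after $\zeta$ is adjoined, $\varphi$ defines an essentially smooth map to $\mathcal W\times\Aa^1$. By (N1) and (N2), the complex \eqref{product} is zero.

\item Suppose that all the $\Theta_b$ are zero, so that $\mathcal L'$ is constant. By (N1), \eqref{product} is the tensor product of the stalks $\Psi_a$ of the nearby cycles of the $\mathcal G_a$. Each of these lies in degrees $\ge0$.

Let $i\in J$. The cycle $\sigma_i$ changes an ordering by an even permutation of the roots on one branch. By Lemma \ref{monodromy}, it acts trivially on $H^0(U_{\bar\eta},\mathcal G_{a_i})$. Apply (N1) with constant sheaves on the other factors. It shows that this nonzero space is the tensor product of $H^0(\Psi_{a_i})$ with a space on which $\sigma_i$ acts trivially. So $\sigma_i$ acts trivially on $H^0(\Psi_{a_i})$, and the $\chi$-part of $\Psi_{a_i}$ lies in degrees $\ge1$.
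\end{itemize}
In either case the $\chi_J$-part of \eqref{product} lies in degrees $\ge|J|$. \qed

\section{Proof of Theorem \ref{vanish}}\label{global}
Let $T=C_1^{ej}$, and let $\mathcal M$ be the derived direct image of $\mathcal S$ under the projection $\overline X\to T$. Then $H^*(X,\Ql)=H^*(T,\mathcal M)$. On a fiber of $X\to T$, the values of $h$ at $ej$ distinct points are prescribed. So these fibers have dimension at most $v-ej$, and (P2) gives
\begin{equation}\label{Mperv}
\mathcal M\in\pD{ej}(T).
\end{equation}

\begin{lem}\label{fiber}
If $J$ is a separated set of blocks collapsed at $\tau\in T(k)$, then the $\chi_J$-part of $\mathcal M_\tau$ lies in degrees $\ge|J|$.
\end{lem}
\begin{proof}
By proper base change, $\mathcal M_\tau=R\Gamma(\overline X_\tau,\mathcal S)$. By (P1), the restriction of $\mathcal S$ to $\overline X_\tau$ lies in $\pD{v-ej}$. The part of $\overline X_\tau$ over $Z$ has dimension at most $v-(e+1)j$. By (P3), cohomology with support in this part vanishes in degrees less than $j$. The $\sigma_i$ with $i\in J$ act trivially on $\overline X_\tau$, and Proposition \ref{stalk} applies at every closed point of the complement.
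\end{proof}

For $I\subseteq\{1,\dots,j\}$, let $T_I\subseteq T$ be the locus where exactly the blocks in $I$ are collapsed. These loci form a $\Gamma$-stable stratification. Let $\mathcal M_I$ be the $\chi_I$-part of $\mathcal M|_{T_I}$. It is enough to show that $H^i_c(T_I,\mathcal M_I)=0$ for $i<j/3$.

Let $\alpha\colon T_I\to C_1^j$ record the first point of each block, and put $\mathcal N=R\alpha_!\mathcal M_I$. We claim that
\begin{equation}\label{Nperv}
\mathcal N\in\pD{2j-|I|}(C_1^j).
\end{equation}
To see this, stratify $T_I$ further. For each block $(x_1,\dots,x_e)$ outside $I$, fix the least $s$ with $x_s\ne x_1$. We count the loss in \eqref{Mperv} block by block.
\begin{itemize}
\item A block in $I$ is subject to $e-1$ equations, so it costs $e-1$ by (P1).
\item A block outside $I$ is subject to $s-2$ equations. Forgetting $x_{s+1},\dots,x_e$ costs a further $e-s$ by (P2). Forgetting $x_s$ is then an affine morphism, because $C_1$ is connected and $x_s\ne x_1$. This last step costs nothing, so the total is $e-2$.
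\end{itemize}
As $ej-(e-1)|I|-(e-2)(j-|I|)=2j-|I|$, the claim follows.

We now bound $H^i(C_1^j,\mathcal N)=H^i_c(T_I,\mathcal M_I)$ in two ways. First, \eqref{Nperv} and (P3) show that it vanishes for $i<j-|I|$.

Second, let $Y\subseteq C_1^j$ be the closed set where the coordinates indexed by $I$ lie over fewer than $|I|/2$ distinct points outside $\Sigma$. Then $\dim Y<j-|I|/2$. Since $\mathcal N\in\pD{j}$, (P3) gives $H^i_Y(C_1^j,\mathcal N)=0$ for $i<|I|/2$. Outside $Y$, Lemma \ref{fiber} shows that the stalks of $\mathcal N$ lie in degrees $\ge|I|/2$. Hence $H^i(C_1^j,\mathcal N)=0$ for $i<|I|/2$.

Finally, $\max(j-|I|,\,|I|/2)\ge j/3$. \qed

\section{Proof of Theorem \ref{middle}}\label{sums}
Let $\mathcal D$ be the $\Fq$-variety of pairs $(g,A)$, where $g\in V$ and $A$ is a monic divisor of $F(g)$ of degree $m$. It is finite \'etale over $V$. Let $\mathcal D^\circ$ be the open and closed subvariety on which $A$ shares $m/r$ roots with each $F_i(g)$. Frobenius permutes the $F_i$ transitively, so every $\Fq$-point of $\mathcal D$ lies in $\mathcal D^\circ$. In particular, we may assume that $r\mid m$. For $\nu\ge1$ put
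\[
S_\nu=\sum_{(g,A)\in\mathcal D^\circ(\mathbb F_{q^\nu})}\mu(A),
\]
with $\mu$ taken over $\mathbb F_{q^\nu}$. Then $S_1=S(m)$.

We first bound the growth of $S_\nu$ in $\nu$. Write $m'=m/r$ and $N'=N/r$, so that $ej<m'<N'-ej$. The sign of Frobenius on the roots of $A$ is $(-1)^m\mu(A)$. So, up to sign, $S_\nu$ is the sum of the Frobenius traces of a lisse sheaf $\mathcal F$ of weight $0$ on $V$. Geometrically, $\mathcal F$ is attached to the torsor $X$ and to the exterior tensor product of $r$ copies of $\wedge^{m'}(\Ql^{N'})$.

Let $\mathrm{std}$ be the standard representation of $S_{N'}$. The irreducible constituents of $\wedge^{m'}(\Ql^{N'})$ are $\wedge^{m'}\mathrm{std}$ and $\wedge^{m'-1}\mathrm{std}$. The restriction of $\mathrm{std}$ to $\Gamma$ contains every character that is nontrivial on exactly one $\sigma_i$. It also contains $N'-1-(e-1)j$ copies of the trivial character. So $\wedge^s\mathrm{std}$ contains $\chi$ whenever $j\le s\le N'-1-(e-2)j$. This range includes $s=m'$ and $s=m'-1$.

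By Theorem \ref{vanish}, $H^i(V_k,\mathcal F^\vee)=0$ for $i<j/3$. By Poincar\'e duality, $H^i_c(V_k,\mathcal F)=0$ for $i>2v-j/3$. The trace formula and Deligne's theorem \cite[Thm.~3.3.1]{Deligne} now give
\begin{equation}\label{growth}
S_\nu=O\big(q^{\nu(v-j/6)}\big)\qquad(\nu\to\infty),
\end{equation}
with a constant that may depend on $n$.

To control this constant we use Lemma \ref{gauss}. Let $\mathcal Y$ be the variety of tuples $(g,A,x,w)$, where $(g,A)\in\mathcal D$, $\deg x<m$, and $w\in W$ satisfies
\[
\mathrm{Frob}_p(w)-w=\tau_A(x).
\]
It is finite \'etale over $\Aa^{v+m}$. Take as additional coordinates the coefficients of $F(g)/A$, and the Witt coordinates of the quotient and remainder of $\tilde x^2\tilde A'$ on division by $\tilde A$. Then $\mathcal Y$ is defined by $O_D(n)$ equations of degree $O_D(1)$ in $O_D(n)$ variables. By Lemma \ref{betti} and duality, the sum of its compactly supported Betti numbers is at most $C_0^{\,n}$.

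Let $q=p^f$. Apply the trace formula to the $\psi$-part of the cohomology of the portion of $\mathcal Y$ over $\mathcal D^\circ$. By Lemma \ref{gauss}, the result is $\gamma^{f\nu m}S_\nu$. Hence
\[
S_\nu=\sum_i n_i\alpha_i^\nu\qquad(\nu\ge1),
\]
where the $\alpha_i$ are distinct complex numbers and the $n_i$ are nonzero integers with $\sum|n_i|\le C_0^{\,n}$. By \eqref{growth}, every $|\alpha_i|$ is at most $q^{v-j/6}$. Setting $\nu=1$ proves the theorem. \qed

\section{Proof of Theorems \ref{class} and \ref{main}}\label{final}
For squarefree $f$, the sum $-\sum_{A\mid f}\mu(A)\deg A$ equals $\deg f$ if $f$ is irreducible, and is zero otherwise. Therefore
\begin{equation}\label{mangoldt}
N\cdot\#\{g\in V(\Fq):F(g)\text{ irreducible}\}=-\sum_{m=0}^N m\,S(m).
\end{equation}
Put $m_0=Dej$, so that $m_0\le v$ and $2m_0<N$. Choose $q_0>D$ with $C_0\le q_0^{c/12}$, and put $\delta=c/13$. By Theorem \ref{middle}, the terms with $m_0<m<N-m_0$ contribute $O_F(q^{(1-\delta)n})$.

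Let $m\le m_0$. The set $V(\Fq)$ is equidistributed modulo every $A$ of degree $m$ coprime to $M$, and no other $A$ of degree $m$ divides a value $F(g)$. So $S(m)=q^va_m$, where
\[
\mathcal E(T)=\sum_{m\ge0}a_mT^m=\prod_{\pi\nmid M}\Big(1-\frac{\omega(\pi)}{|\pi|}T^{\deg\pi}\Big).
\]
Passing to the complementary divisor gives $S(N-m)=\mu_V\,q^va_m$.

Let $\mathcal Z(T)$ be the zeta function, over $\Fq$, of the function field of the curve $\Phi=0$. Raising to the power $P$ permutes the residues modulo $\pi$. So for almost all $\pi$, the number $\omega(\pi)$ counts the places of residue degree one above $\pi$. It follows that the Euler product of $\mathcal E(T)\mathcal Z(T/q)$ converges absolutely for $|T|<q^{1/2}$. By Weil's theorem, $\mathcal E$ is holomorphic in this disc, and $\mathcal E(1)=0$. In particular $a_m=O_F(q^{-m/3})$. Moreover, Abel's theorem gives
\[
-\mathcal E'(1)=\lim_{T\to1^-}\mathcal E(T)\prod_\pi\Big(1-\frac{T^{\deg\pi}}{|\pi|}\Big)^{-1}=\mathfrak S_M .
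\]
The remaining terms of \eqref{mangoldt} therefore add up to
\begin{align*}
-q^v\sum_{m\le m_0}\big(m+\mu_V(N-m)\big)a_m
&=-q^v\big((1-\mu_V)\mathcal E'(1)+\mu_VN\mathcal E(1)\big)+O_F\big(nq^{n-m_0/3}\big)\\
&=(1-\mu_V)\,\mathfrak S_M\,q^v+O_F\big(q^{(1-\delta)n}\big).
\end{align*}
This proves Theorem \ref{class}.

If $n$ is large and $F(g)$ is irreducible, then $F(g)$ is coprime to $M$. The $g$ of degree $n$ with $F(g)$ coprime to $M$ form a disjoint union of
\[
(q-1)\,|M|\prod_{\pi\mid M}\Big(1-\frac{\omega(\pi)}{|\pi|}\Big)
\]
sets $V(\Fq)$, each of size $q^n/|M|$. The average of $1-\mu_V$ over these sets is $\Lambda_F(n)$. Summing Theorem \ref{class} over them gives Theorem \ref{main}. \qed

\begin{thebibliography}{EVW16}
\bibitem[AS88]{AS} A.~Adolphson and S.~Sperber. On the degree of the $L$-function associated with an exponential sum. \emph{Compositio Math.} 68 (1988), 125--159.
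\bibitem[BS12]{BS} L.~Bary-Soroker. Irreducible values of polynomials. \emph{Adv. Math.} 229 (2012), 854--874.
\bibitem[BH62]{BH} P.~T. Bateman and R.~A. Horn. A heuristic asymptotic formula concerning the distribution of prime numbers. \emph{Math. Comp.} 16 (1962), 363--367.
\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100 (1982).
\bibitem[CCG08]{CCG} B.~Conrad, K.~Conrad and R.~Gross. Prime specialization in genus 0. \emph{Trans. Amer. Math. Soc.} 360 (2008), 2867--2908.
\bibitem[Del80]{Deligne} P.~Deligne. La conjecture de Weil II. \emph{Publ. Math. IH\'ES} 52 (1980), 137--252.
\bibitem[DM96]{DM} J.~D. Dixon and B.~Mortimer. \emph{Permutation Groups}. Graduate Texts in Mathematics 163, Springer, 1996.
\bibitem[EVW16]{EVW} J.~S. Ellenberg, A.~Venkatesh and C.~Westerland. Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields. \emph{Ann. of Math.} 183 (2016), 729--786.
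\bibitem[Ent16]{Entin} A.~Entin. On the Bateman--Horn conjecture for polynomials over large finite fields. \emph{Compos. Math.} 152 (2016), 2525--2544.
\bibitem[Ill94]{Illusie} L.~Illusie. Autour du th\'eor\`eme de monodromie locale. \emph{Ast\'erisque} 223 (1994), 9--57.
\bibitem[Kat01]{Katz} N.~M. Katz. Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.} 7 (2001), 29--44.
\bibitem[KL85]{KL} N.~M. Katz and G.~Laumon. Transformation de Fourier et majoration de sommes exponentielles. \emph{Publ. Math. IH\'ES} 62 (1985).
\bibitem[Pol08]{Pollack} P.~Pollack. Simultaneous prime specializations of polynomials over finite fields. \emph{Proc. Lond. Math. Soc.} 97 (2008), 545--567.
\bibitem[Rib76]{Ribet} K.~A. Ribet. Galois action on division points of abelian varieties with real multiplications. \emph{Amer. J. Math.} 98 (1976), 751--804.
\bibitem[Saw21]{Sawin} W.~Sawin. Square-root cancellation for sums of factorization functions over short intervals in function fields. \emph{Duke Math. J.} 170 (2021), 997--1026.
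\bibitem[SS22a]{SS1} W.~Sawin and M.~Shusterman. On the Chowla and twin primes conjectures over $\mathbb F_q[T]$. \emph{Ann. of Math.} 196 (2022), 457--506.
\bibitem[SS22b]{SS2} W.~Sawin and M.~Shusterman. M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields. \emph{Invent. Math.} 229 (2022), 751--927.
\bibitem[Swa62]{Swan} R.~G. Swan. Factorization of polynomials over finite fields. \emph{Pacific J. Math.} 12 (1962), 1099--1106.
\end{thebibliography}

\end{document}
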